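\documentclass{article}

\usepackage[a4paper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\eps}{\varepsilon}
\newcommand{\EL}{\mathsf{EL}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Inj}{\mathrm{Inj}}
\newcommand{\Vol}{\mathrm{Vol}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{A uniform lower bound on the tau constant of metrized graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

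\maketitle

\begin{abstract}
Let $\Gamma$ be a metrized graph of total length $\ell(\Gamma)$ and let $\tau(\Gamma)=\frac14\int_\Gamma(\partial_x r(p,x))^2\,dx$ be its tau constant, where $r$ is the effective resistance. We show that
\[
\tau(\Gamma)\geq \frac{\ell(\Gamma)}{235}\,,
\]
which settles the lower bound conjecture of Baker and Rumely. The proof expresses the diagonal of a spectral kernel through extremal lengths, and bounds the sum of these by a sharp transference inequality for Euclidean lattices. The constant is close to the best possible: there are planar cubic graphs with $\tau(\Gamma)\leq(\frac1{198}+o(1))\ell(\Gamma)$. These graphs disprove Cinkir's conjecture that the best constant is $\frac1{108}$.
\end{abstract}

\section{Introduction}

Let $\Gamma$ be a \emph{metrized graph}: a finite connected graph, with loops and multiple edges allowed, in which each edge $e$ is a segment of length $L_e>0$. Write $\ell(\Gamma)=\sum_e L_e$. Regard each segment as a wire whose resistance is its length, and let $r(x,y)$ be the effective resistance between points $x,y\in\Gamma$. The \emph{tau constant} of $\Gamma$ is
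\[
\tau(\Gamma)=\frac14\int_\Gamma\big(\partial_x r(p,x)\big)^2\,dx\,.
\]
It does not depend on the point $p$, and $\tau(\Gamma)\ell(\Gamma)$ is the sum of the reciprocal eigenvalues of the Laplacian attached to the canonical measure of Chinburg and Rumely \cite{CR93}, see \cite[Section 14]{BR07}. The ratio $\tau(\Gamma)/\ell(\Gamma)$ is scale invariant and at most $1/4$. Baker and Rumely \cite[Section 14]{BR07} conjectured that it is bounded below by a positive constant independent of $\Gamma$. We prove this conjecture.

\begin{theorem}\label{thm:main}
Every metrized graph $\Gamma$ satisfies
\[
\tau(\Gamma)\geq\frac{\ell(\Gamma)}{235}\,.
\]
\end{theorem}

We call $\Gamma$ \emph{$k$-edge-connected} if at least $k$ edges leave every nonempty proper subset of its vertices. Theorem \ref{thm:main} is deduced from the case $k=3$ of the next bound.

\begin{theorem}\label{thm:connected}
Let $k\geq3$, let $\Gamma$ be a $k$-edge-connected metrized graph with at least one edge, and put $t=\tau(\Gamma)/\ell(\Gamma)$. Then
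\begin{equation}\label{eq:cubic}
27\,t\,(1-4t)^2\geq\Big(1-\frac2k\Big)^2\,.
\end{equation}
In particular, for $k=3,4,5,6$ the ratio $t$ exceeds $\frac1{235},\frac1{100},\frac1{67},\frac1{52}$, respectively.
\end{theorem}

Cinkir \cite{Cin11a,Cin16} refined the conjecture by proposing that the infimum of $\tau/\ell$ is $1/108$, a value approached by hexagonal nets on a torus. By Theorem \ref{thm:connected} the proposed bound holds for all $4$-edge-connected graphs. It is false in general.

\begin{theorem}\label{thm:examples}
For every $\eps>0$ there is a simple planar cubic metrized graph $\Gamma$ with
\[
\tau(\Gamma)\leq\Big(\frac1{198}+\eps\Big)\ell(\Gamma)\,.
\]
\end{theorem}

The infimum of $\tau/\ell$ therefore lies in $[\frac1{235},\frac1{198}]$. We do not determine its exact value.

\subsection{Related work}

To our knowledge, the lower bounds on $\tau/\ell$ previously available for arbitrary graphs all tend to zero with the size of the graph. Baker and Rumely \cite{BR07} give one inversely proportional to the number of edges, and Cinkir \cite{Cin12} gives one inversely proportional to the number of vertices. Cinkir verified the conjecture for several classes, among them graphs of minimum degree at least three with equal edge lengths \cite{Cin11a}. In \cite{Cin12} he proved that $\tau/\ell\geq\frac1{12}(1-\frac4k)^2$ for $k$-edge-connected graphs with $k\geq5$, and reduced the general conjecture to cubic graphs, to which that bound does not apply. His bound is $\frac1{300}$ for $k=5$ and $\frac1{108}$ for $k=6$. For large $k$ it remains stronger than \eqref{eq:cubic}.

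Much of the interest in $\tau$ comes from reduction graphs of algebraic curves. It enters Cinkir's lower bound for Zhang's $\varphi$-invariant \cite{Cin11b}, which is an input to the quantitative Manin--Mumford and Mordell theorems of \cite{LSW21,YYZ26}; see \cite{Wil26} for a recent archimedean lower bound. The formula for $\varphi$ contains a further positive term besides a multiple of $\tau$, and Cinkir's theorem left the conjecture on $\tau$ open. De Jong and Shokrieh \cite{dJS23} related $\tau$ to the second moment of the tropical Jacobian. Their identity (Proposition \ref{prop:dJS} below) is essential to our proof.

Our argument has a parallel in the work of Gross, Lachman and Nachmias \cite{GLN24} on small eigenvalues of hyperbolic surfaces, which builds on \cite{LOG18}. They control the diagonal of a spectral kernel by an extremal length, using the normalized kernel as a test function. Bottlenecks rule out a bound valid at every point, so they bound the diagonal on average, in terms of one total weighted volume. We prove a similar averaged bound for the spectral kernel of one-forms at the eigenvalue zero, with $\ell(\Gamma)$ as the volume. The extremal length estimate itself requires a different argument, see Remark \ref{rmk:intuition}.

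\subsubsection{Continuous analogue}

Let $S$ be a compact hyperbolic surface of genus $g$, and let $I(S)$ be the mean over $S$ of $(\Inj(x)\wedge1)^{-2}$, where $\Inj$ is the injectivity radius. Write $A\lesssim B$ when $A\leq CB$ for an absolute constant $C$. The main result of \cite{GLN24} is the eigenvalue bound $\lambda_k\gtrsim k^2/(I(S)g^2)$ for $1\leq k\leq 2g-3$. Combining their rescaling by the injectivity radius with our estimates gives a companion bound for the period lattice.

\begin{theorem}\label{thm:surface}
Let $\alpha_1,\ldots,\alpha_k$ be linearly independent real harmonic one-forms on $S$ with integer periods. Then
\[
\sum_{i=1}^k\frac1{\norm{\alpha_i}_{L^2}^2}\lesssim I(S)\,g\,.
\]
In particular, $\max_i\norm{\alpha_i}^2_{L^2}\gtrsim k/(I(S)g)$.
\end{theorem}

\subsection{Extremal length}

We need the extremal length of one family of curves for each edge.

\begin{definition}[Extremal length of an edge]
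For an edge $e$ of $\Gamma$ which is not a bridge, let
\[
\EL(e)=\sup_\rho\frac{\inf_\gamma\big(\int_\gamma\rho\,dx\big)^2}{\int_\Gamma\rho^2\,dx}\,,
\]
where $\gamma$ runs over the simple cycles containing $e$, and $\rho$ over the nonzero nonnegative elements of $L^2(\Gamma)$.
\end{definition}

The ratio $\EL(e)/L_e$ can be arbitrarily large, even in a highly connected graph. The geometric heart of the paper is a bound on sums of these quantities.

\begin{theorem}\label{thm:EL}
For every metrized graph $\Gamma$ and every spanning tree $T$ of $\Gamma$,
\begin{equation}\label{eq:EL}
\sum_{e\notin T}\EL(e)\leq\frac32\,\ell(\Gamma)-6\,\tau(\Gamma)\,.
\end{equation}
\end{theorem}

\begin{remark}\label{rmk:intuition}
We will see that $12\tau(\Gamma)\geq\sum_eL_ea_e^2$, where $a_e=L_e/\EL(e)$. The numbers $a_e$ add up to the first Betti number, so in a cubic graph their mean exceeds $1/3$. With equal lengths this gives the constant $1/108$. With unequal lengths, the danger is that $a_e$ is small on the edges that carry most of the length. Theorem \ref{thm:EL} excludes this in a $3$-edge-connected graph, whose edges are covered by the complements of three spanning trees.

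The graph version of the estimate in \cite{GLN24} bounds $\EL(e)$ by the length of a shortest cycle through $e$. That loses an unbounded factor on cubic graphs of large girth. We instead treat all the edges outside $T$ together, by showing that each makes an additive contribution to the second moment of the lattice of integer flows.
\end{remark}

\subsection*{Organization}
Section \ref{sec:prelim} collects known facts about flows and resistances. Theorem \ref{thm:EL} is proved in Section \ref{sec:EL}, and Theorems \ref{thm:main} and \ref{thm:connected} are derived from it in Section \ref{sec:lower}. Section \ref{sec:surface} treats surfaces, and Section \ref{sec:sharp} constructs the graphs of Theorem \ref{thm:examples}.

\section{Geometric preliminaries}\label{sec:prelim}

Orient the edges of $\Gamma$, so that one-forms are identified with functions, and let $\ip{\cdot}{\cdot}$ be the inner product of $L^2(\Gamma)$. A \emph{flow} is a function $\theta$ with a constant value $\theta_e$ on each edge $e$, such that inflow equals outflow at every vertex. The flows are the harmonic one-forms of $\Gamma$. They form a Euclidean space $H$, with $\norm\theta^2=\sum_eL_e\theta_e^2$, and the integer-valued flows form a lattice $\Lambda_\Gamma$ of full rank in $H$.

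Given an orthonormal basis $(\phi_j)$ of $H$, the spectral kernel is $\sum_j\phi_j(e)\phi_j(f)$. We denote its rows and its diagonal by
\[
w_e=\sum_j\phi_j(e)\,\phi_j\in H\,,\qquad \mu_e=\sum_j\phi_j(e)^2=\norm{w_e}^2\,.
\]
The vector $w_e$ is characterized by
\begin{equation}\label{eq:reproduce}
\ip{w_e}{\theta}=\theta_e\qquad\text{for all }\theta\in H\,.
\end{equation}
Thus $\mu_e>0$ exactly when $e$ is not a bridge. The first lemma is a form of Duffin's theorem \cite{Duf62}.

\begin{lemma}\label{lem:kernel}
If $e$ is not a bridge, then $\EL(e)=1/\mu_e$.
\end{lemma}

\begin{proof}
Take $\rho=|w_e|$. A simple cycle $\gamma$ through $e$, viewed as a flow, satisfies $\int_\gamma\rho\,dx\geq|\ip{w_e}{\gamma}|=1$. Since $\int\rho^2=\mu_e$, we get $\EL(e)\geq1/\mu_e$.

By \eqref{eq:reproduce}, the normalized kernel $\theta=w_e/\mu_e$ has the least norm among flows with $\theta_e=1$. Decompose it as a positive combination of simple cycles, each traversing its edges in the direction of $\theta$. Every one of these cycles contains $e$, since removing a cycle that avoids $e$ would lower the norm. The coefficients therefore add up to $1$, and for every $\rho$,
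\[
\inf_\gamma\int_\gamma\rho\,dx\leq\int_\Gamma|\theta|\rho\,dx\leq\norm\theta\,\norm\rho\,.
\]
Hence $\EL(e)\leq\norm\theta^2=1/\mu_e$.
\end{proof}

The next lemma is also standard \cite{BR07,Cin11a}.

\begin{lemma}\label{lem:edge}
Let $p$ be a vertex. Parametrize an edge $e$ by $x\in[0,L_e]$, starting from its tail $v$, and let $i$ be the unit electric current from $p$ to $v$. Then
\begin{equation}\label{eq:parabola}
r(p,x)=r(p,v)+(1+2i_e)\,x-\mu_ex^2\,.
\end{equation}
Consequently, if $J\subseteq e$ is a segment of length $s$ on which $r(p,\cdot)$ has mean slope $m$, then
\begin{equation}\label{eq:segment}
\int_J\big(\partial_xr(p,x)\big)^2dx=sm^2+\tfrac13s^3\mu_e^2\,.
\end{equation}
In particular,
\begin{equation}\label{eq:tau_kernel}
12\,\tau(\Gamma)\geq\sum_eL_e^3\mu_e^2\,.
\end{equation}
\end{lemma}

\begin{proof}
The current $i$ is constant on each edge, is orthogonal to $H$, and has $\norm i^2=r(p,v)$. The one-form $i+\one_{[0,x]}$ carries one unit from $p$ to $x$. By Thomson's principle, $r(p,x)$ is its squared distance from $H$. Its projection onto $H$ is $xw_e$, by \eqref{eq:reproduce}. Thus $r(p,x)=\norm{i+\one_{[0,x]}}^2-x^2\mu_e$, which is \eqref{eq:parabola}.

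If $x_0$ is the midpoint of $J$, then the slope on $J$ is $m-2\mu_e(x-x_0)$. Integrating its square gives \eqref{eq:segment}, and summing over all edges gives \eqref{eq:tau_kernel}.
\end{proof}

For a lattice $\Lambda$ of full rank in a Euclidean space $V$, define the \emph{second moment}
\[
M(\Lambda)=\int_{V/\Lambda}\dist(x,\Lambda)^2\,dx\,.
\]
Here and below, tori carry their Haar probability measure. Equivalently, $M(\Lambda)$ is the mean of $\norm x^2$ over the Voronoi cell of the origin.

\begin{proposition}[de Jong--Shokrieh \cite{dJS23}]\label{prop:dJS}
Every metrized graph $\Gamma$ satisfies
\[
M(\Lambda_\Gamma)=\frac{\ell(\Gamma)}8-\frac{\tau(\Gamma)}2\,.
\]
\end{proposition}

Finally, we recall a consequence of tree packing, used by Jaeger \cite{Jae79} for $k=3$.

\begin{lemma}\label{lem:trees}
A $k$-edge-connected graph has spanning trees $T_1,\ldots,T_k$ such that each edge belongs to at most two of them.
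\end{lemma}

\begin{proof}
By the theorem of Nash-Williams and Tutte \cite{NW61,Tut61}, a $2k$-edge-connected multigraph has $k$ edge-disjoint spanning trees. Apply it after doubling every edge.
\end{proof}

\section{Extremal length and the lattice of flows}\label{sec:EL}

Suppose that we prescribe the values of a flow modulo $1$ on the edges outside a spanning tree, one edge at a time and uniformly at random. We show that prescribing the value on $e$ raises the expected minimal energy by at least $\EL(e)/12$, whichever edges came before. To compare the two minima we shift the flow by a multiple of the normalized kernel $w_e/\mu_e$. The shift changes the earlier prescribed values, but it preserves their distribution. This argument works in any lattice.

\subsection{A transference inequality}

Let $\Lambda^*=\{w\in V:\ip wz\in\Z\text{ for all }z\in\Lambda\}$ denote the dual lattice.

\begin{proposition}\label{prop:transference}
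Let $\Lambda$ be a lattice of full rank in a Euclidean space $V$. If $w_1,\ldots,w_n\in\Lambda^*$ are linearly independent, then
\[
M(\Lambda)\geq\frac1{12}\sum_{j=1}^n\frac1{\norm{w_j}^2}\,.
\]
\end{proposition}

Equality holds when the $w_j$ form an orthogonal basis of $\Lambda^*$. The case $n=1$ is elementary, and it also follows from the known bound of $M(\Lambda)$ from below by one third of the squared covering radius \cite{Aut13,Mag20}. What matters for us is that the contributions add up without any orthogonality assumption.

\begin{proof}
Write $\T=\R/\Z$. Set $F_0=0$, and for $1\leq m\leq n$ and $y\in\T^m$ put
\[
F_m(y)=\min\big\{\norm x^2: x\in V,\ \ip{w_j}{x}\equiv y_j \ (\mathrm{mod}\ 1)\text{ for }1\leq j\leq m\big\}\,.
\]
If $G$ is the Gram matrix of $w_1,\ldots,w_m$, then $F_m(y)$ is the minimum of $z^{\top}G^{-1}z$ over the lifts $z\in\R^m$ of $y$. So $F_m$ is well defined and continuous. The map $x\mapsto(\ip{w_j}x)_{j\leq n}$ induces a surjective homomorphism $\pi:V/\Lambda\to\T^n$, which preserves Haar measure. Since $\dist(x,\Lambda)^2\geq F_n(\pi(x))$, we have $M(\Lambda)\geq\int_{\T^n}F_n$. It therefore suffices to prove that
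\begin{equation}\label{eq:step}
\int_{\T^m}F_m\geq\int_{\T^{m-1}}F_{m-1}+\frac1{12\norm{w_m}^2}\qquad(1\leq m\leq n)\,.
\end{equation}

Put $w=w_m$, $\mu=\norm w^2$ and $b=(\ip{w_j}w/\mu)_{j<m}$, and fix $y\in\T^{m-1}$. Suppose that $x\in V$ satisfies $\ip{w_j}x\equiv y_j$ for $j<m$, and let $s=\ip wx\in\R$. For every $u\in\R$,
\[
\norm x^2=\Big\|x-\frac{u}{\mu}w\Big\|^2+\frac{2us-u^2}\mu\geq F_{m-1}(y-ub)+\frac{2us-u^2}\mu\,.
\]
Hence $\norm x^2\geq c(s)$, where
\begin{equation}\label{eq:c}
c(s)=\max_{|u|\leq1/2}\Big[F_{m-1}(y-ub)+\frac{2us-u^2}\mu\Big]\,.
\end{equation}
It follows that
\begin{equation}\label{eq:Fc}
F_m(y,s)\geq\inf_{q\in\Z}c(s+q)\qquad\text{for all }s\in\R\,.
\end{equation}

The function $c$ is finite and convex, as a maximum of affine functions, and $c(s)\geq(|s|-\frac14)/\mu$. So it attains its minimum at some $s_*$. The continuous function $c(s+\frac12)-c(s-\frac12)$ is nonpositive at $s_*-\frac12$ and nonnegative at $s_*+\frac12$, and thus vanishes at some $s_0$. In other words, $c$ takes the same value at the two endpoints of $J=[s_0-\frac12,s_0+\frac12]$. By convexity, $c$ is at most this value on $J$ and at least this value outside the interior of $J$. For $s\in J$, the infimum in \eqref{eq:Fc} is therefore $c(s)$.

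We integrate over $J$, and at the point $s=s_0+u$ we use $u$ as the competitor in \eqref{eq:c}:
\begin{align*}
\int_\T F_m(y,s)\,ds&\geq\int_{-1/2}^{1/2}\Big[F_{m-1}(y-ub)+\frac{2us_0+u^2}\mu\Big]du\\
&=\int_{-1/2}^{1/2}F_{m-1}(y-ub)\,du+\frac1{12\mu}\,.
\end{align*}
The point $s_0$ depends on $y$, but it no longer appears. Integrating over $y\in\T^{m-1}$ and using translation invariance gives \eqref{eq:step}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:EL}}

By \eqref{eq:reproduce}, every $w_e$ belongs to $\Lambda_\Gamma^*$. For $f\notin T$ let $\gamma_f$ be the unique cycle in $T\cup f$, oriented along $f$. For $e,f\notin T$, the product $\ip{w_e}{\gamma_f}$ is $1$ if $e=f$ and $0$ otherwise. Hence the vectors $w_e$ with $e\notin T$ are linearly independent. Lemma \ref{lem:kernel}, Proposition \ref{prop:transference} and Proposition \ref{prop:dJS} now give
\[
\sum_{e\notin T}\EL(e)=\sum_{e\notin T}\frac1{\norm{w_e}^2}\leq12\,M(\Lambda_\Gamma)=\frac32\,\ell(\Gamma)-6\,\tau(\Gamma)\,,
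\]
as claimed. \qed

\section{Proof of the lower bound on the tau constant}\label{sec:lower}

\subsection{Proof of Theorem \ref{thm:connected}}

Write $\ell=\ell(\Gamma)$ and $\tau=\tau(\Gamma)$, and note that $\Gamma$ has no bridges. Each edge lies outside at least $k-2$ of the trees in Lemma \ref{lem:trees}. Adding \eqref{eq:EL} over these $k$ trees yields
\begin{equation}\label{eq:total}
\sum_e\EL(e)\leq\frac{3k}{2(k-2)}\,(\ell-4\tau)\,.
\end{equation}
By H\"older's inequality, Lemma \ref{lem:kernel} and \eqref{eq:tau_kernel},
\[
\ell^3=\bigg(\sum_e\Big(\frac{L_e^3}{\EL(e)^2}\Big)^{1/3}\EL(e)^{2/3}\bigg)^3\leq\Big(\sum_eL_e^3\mu_e^2\Big)\Big(\sum_e\EL(e)\Big)^2\leq12\,\tau\Big(\sum_e\EL(e)\Big)^2\,.
\]
Inserting \eqref{eq:total} and dividing by $\ell^3$ gives \eqref{eq:cubic}.

The polynomial $P(t)=27t(1-4t)^2$ is increasing on $[0,\frac1{12}]$. The numerical bounds thus follow from
\begin{align*}
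P\big(\tfrac1{235}\big)&=\frac{1440747}{12977875}<\frac19\,,&
P\big(\tfrac1{100}\big)&=\frac{248832}{1000000}<\frac14\,,\\
P\big(\tfrac1{67}\big)&=\frac{107163}{300763}<\frac9{25}\,,&
P\big(\tfrac1{52}\big)&=\frac{62208}{140608}<\frac49\,.
\end{align*}
This completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:main}}

We remove small edge cuts without changing the lattice, as in the $3$-edge-connectivization of Caporaso and Viviani \cite{CV10}. The proof is by induction on the number of edges; for a single point, $\tau=\ell=0$. If $f$ is not a loop, then forgetting the value on $f$ is a linear bijection from the flows of $\Gamma$ to those of the contraction $\Gamma/f$, and it identifies the integer flows.

Suppose first that $f$ is a bridge. All flows vanish on $f$, so this bijection is an isometry. Proposition \ref{prop:dJS} gives $\tau(\Gamma)=\tau(\Gamma/f)+L_f/4$, and the induction hypothesis applies.

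Suppose next that exactly two edges $e,f$ leave some set of vertices. Then $|\theta_e|=|\theta_f|$ for every flow $\theta$. Let $\Gamma'$ be $\Gamma/f$ with the length of $e$ changed to $L_e+L_f$. The lattices $\Lambda_\Gamma$ and $\Lambda_{\Gamma'}$ are isometric and $\ell(\Gamma)=\ell(\Gamma')$. Hence $\tau(\Gamma)=\tau(\Gamma')$ by Proposition \ref{prop:dJS}, and the induction hypothesis applies again.

In the remaining case $\Gamma$ is $3$-edge-connected, and Theorem \ref{thm:connected} gives the result. \qed

\section{Harmonic form bound}\label{sec:surface}

To prove Theorem \ref{thm:surface}, we compare $H_1(S,\Z)$ with the lattice of flows of a graph drawn on $S$. As in \cite{GLN24}, distances near $x$ are measured in units of $\Inj(x)\wedge1$.

\begin{lemma}\label{lem:net}
There are a connected graph $\Gamma$ with $O(I(S)g)$ edges and a piecewise geodesic map $\Gamma\to S$, surjective on first homology, such that every harmonic one-form $\alpha$ on $S$ satisfies
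\begin{equation}\label{eq:sampling}
\sum_e\Big(\int_e\alpha\Big)^2\lesssim\norm\alpha_{L^2}^2\,.
\end{equation}
\end{lemma}

\begin{proof}
The function $\delta(x)=(\Inj(x)\wedge1)/100$ is $\frac1{100}$-Lipschitz. Choose a maximal set $N\subseteq S$ for which the open balls $B(x,\delta(x))$, $x\in N$, are disjoint. Each of these balls contributes at least a positive constant to $\int_S\delta^{-2}$, so $|N|\lesssim I(S)\Vol(S)\lesssim I(S)g$. By maximality and the Lipschitz bound, the balls $U_x=B(x,3\delta(x))$, $x\in N$, cover $S$. The balls $D_x=B(x,20\delta(x))$ are embedded discs on which $\delta/\delta(x)\in[\frac45,\frac65]$. Comparing areas shows that each point of $S$ lies in boundedly many of them.

Join distinct $x,y\in N$ by a shortest geodesic whenever $U_x$ meets $U_y$. In that case $\dist(x,y)<7\delta(x)$, and $D_x$ contains $U_x$, $U_y$ and this geodesic. The resulting graph $\Gamma$ is connected and has bounded degrees, so it has $O(I(S)g)$ edges. Cutting a closed curve into arcs, each inside some $U_x$, shows that it is homotopic to a closed walk in $\Gamma$.

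On $D_x$ we can write $\alpha=dh$ with $h$ harmonic. A conformal map of $D_x$ onto the unit disc, taking $x$ to $0$, takes each neighbor $y$ of $x$ into the disc of radius $1/2$. The interior gradient estimate for harmonic functions and the conformal invariance of energy give $|h(y)-h(x)|^2\lesssim\int_{D_x}|\alpha|^2$. Summing over the edges, and using the bounds on degrees and overlaps, proves \eqref{eq:sampling}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:surface}}

Give $H_1(S,\R)$ the Euclidean norm dual to the $L^2$ norm on harmonic forms. Let $\Gamma$ be the graph of Lemma \ref{lem:net}, with all edges assigned length $1$. The induced map $A:H\to H_1(S,\R)$ is onto and takes $\Lambda_\Gamma$ into $H_1(S,\Z)$. By \eqref{eq:sampling} and the Cauchy--Schwarz inequality, $\norm A\lesssim1$. The induced homomorphism of tori preserves Haar measure, so by Proposition \ref{prop:dJS},
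\[
M\big(H_1(S,\Z)\big)\leq\norm A^2M(\Lambda_\Gamma)\leq\norm A^2\,\frac{\ell(\Gamma)}8\lesssim I(S)g\,.
\]
The forms $\alpha_i$ are linearly independent vectors of the lattice dual to $H_1(S,\Z)$, and Proposition \ref{prop:transference} finishes the proof. \qed

\section{Near-sharpness}\label{sec:sharp}

We prove Theorem \ref{thm:examples} by repeatedly replacing vertices with small triangles. Such a replacement adds length to first order in the size of the triangle, but changes $\tau$ only to second order.

Let $\Gamma$ be a simple cubic metrized graph, and let $v$ be a vertex whose edges $e_1,e_2,e_3$ are all longer than $s$. Let $v_j$ be the point at distance $s$ from $v$ along $e_j$. The \emph{$s$-truncation} of $\Gamma$ at $v$ is the graph $\Gamma'$ obtained by deleting the three segments $[v,v_j)$ and joining $v_j$ to $v_{j+1}$ by a new edge $f_j$ of length $3s$, with indices modulo $3$. It is again simple and cubic, it is planar if $\Gamma$ is, and $\ell(\Gamma')=\ell(\Gamma)+6s$.

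\begin{lemma}\label{lem:truncate}
Put $K=\mu_{e_1}+\mu_{e_2}+\mu_{e_3}$. Truncation leaves $\mu_e$ unchanged on every old edge, including the three shortened ones. Moreover,
\[
\sum_{j=1}^3\mu_{f_j}=\frac1{3s}+\frac K3\qquad\text{and}\qquad\tau(\Gamma')\leq\tau(\Gamma)+\frac{s^2K}3\,.
\]
\end{lemma}

\begin{proof}
Orient the $e_j$ away from $v$, and $f_j$ from $v_j$ to $v_{j+1}$. Abbreviate $\theta_j=\theta_{e_j}$, $w_j=w_{e_j}$ and $\mu_j=\mu_{e_j}$. Every flow on $\Gamma$ has $\sum_j\theta_j=0$, and so $\sum_jw_j=0$.

Transfer a flow $\theta$ to $\Gamma'$ by keeping its values on the old edges and giving $f_j$ the value $(\theta_{j+1}-\theta_j)/3$. The result is a flow of the same norm, because
\[
3s\sum_j\frac{(\theta_{j+1}-\theta_j)^2}9=s\sum_j\theta_j^2\,.
\]
It is orthogonal to the unit flow $\gamma$ around the triangle, which has $\norm\gamma^2=9s$. The first Betti number has grown by one, so the space of flows on $\Gamma'$ is the orthogonal sum $H\oplus\R\gamma$. By \eqref{eq:reproduce}, the vectors $w_e$ of the old edges are unchanged under this identification, and
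\[
w_{f_j}=\frac{w_{j+1}-w_j}3+\frac\gamma{9s}\,.
\]
The parallelogram law gives $\norm{w_{j+1}-w_j}^2=2K-3\mu_{j+2}$. Therefore
\begin{equation}\label{eq:new_mu}
\mu_{f_j}=\frac{1+s(2K-3\mu_{j+2})}{9s}\,,
\end{equation}
and summing over $j$ proves the first formula.

Now fix a vertex $p\neq v$ of $\Gamma$. Truncation is a star--triangle transformation, so $r(p,\cdot)$ is unchanged on the common part of $\Gamma$ and $\Gamma'$. The unit current $i$ from $p$ to $v$ has $\sum_ji_{e_j}=-1$. By \eqref{eq:parabola}, the mean slopes $m_j$ of $r(p,\cdot)$ on the segments $[v,v_j]$ satisfy $\sum_jm_j=1-sK$. By \eqref{eq:segment}, these segments contribute
\begin{equation}\label{eq:star}
s\sum_jm_j^2+\frac{s^3}3\sum_j\mu_j^2
\end{equation}
to $4\tau(\Gamma)$. In $\Gamma'$, the mean slope on $f_j$ is $(m_{j+1}-m_j)/3$. By \eqref{eq:segment} and \eqref{eq:new_mu}, the contribution of the triangle to $4\tau(\Gamma')$ is
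\begin{multline*}
\frac s3\sum_j(m_{j+1}-m_j)^2+\frac s9\sum_j\big(1+s(2K-3\mu_j)\big)^2\\
=s\sum_jm_j^2-\frac s3(1-sK)^2+\frac s3+\frac{2s^2K}3+s^3\sum_j\mu_j^2\,.
\end{multline*}
Subtracting \eqref{eq:star}, we find
\[
4\tau(\Gamma')-4\tau(\Gamma)=\frac{4s^2K}3-\frac{s^3}3\Big(K^2-2\sum_j\mu_j^2\Big)\,.
\]
Since $w_3=-w_1-w_2$, the last bracket equals $4(\mu_1\mu_2-\ip{w_1}{w_2}^2)$, which is nonnegative.
\end{proof}

\subsection{Proof of Theorem \ref{thm:examples}}

Let $\Gamma_0$ be the complete graph on four vertices with all edges of length $4$, and put $s_n=3^{-n}$. Obtain $\Gamma_{n+1}$ by performing an $s_n$-truncation at each vertex of $\Gamma_n$ in turn. This is possible because every edge of $\Gamma_n$ has length at least $4s_n$. Indeed, if that holds for $n$, then in $\Gamma_{n+1}$ the old edges have length at least $2s_n=6s_{n+1}$ and the new ones have length $9s_{n+1}$.

The graph $\Gamma_n$ is simple, planar and cubic, and has $4\cdot3^n$ vertices. Each round adds $4\cdot3^n\cdot6s_n=24$ to the length, so $\ell(\Gamma_n)=24(n+1)$.

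Let $Q_n=\sum_e\mu_e$, computed in $\Gamma_n$. The values of $K$ at the vertices of $\Gamma_n$ add up to $2Q_n$, and none of them is affected by truncations at other vertices. Lemma \ref{lem:truncate} therefore gives
\[
Q_{n+1}=\frac53\,Q_n+\frac43\,9^n\,,\qquad\tau(\Gamma_{n+1})\leq\tau(\Gamma_n)+\frac23\,9^{-n}Q_n\,.
\]
The first relation is solved by $Q_n=\frac2{11}9^n+(Q_0-\frac2{11})(\frac53)^n$. Substituting in the second and summing yields $\tau(\Gamma_n)\leq\frac4{33}n+O(1)$. Hence
\[
\limsup_{n\to\infty}\frac{\tau(\Gamma_n)}{\ell(\Gamma_n)}\leq\frac4{33\cdot24}=\frac1{198}\,,
\]
which proves the theorem. \qed

\begin{thebibliography}{Cin11b}

\bibitem[Aut13]{Aut13} P. Autissier, \emph{Un lemme matriciel effectif}, Math. Z. 273 (2013).

\bibitem[BR07]{BR07} M. Baker and R. Rumely, \emph{Harmonic analysis on metrized graphs}, Canad. J. Math. 59 (2007).

\bibitem[CV10]{CV10} L. Caporaso and F. Viviani, \emph{Torelli theorem for graphs and tropical curves}, Duke Math. J. 153 (2010).

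\bibitem[CR93]{CR93} T. Chinburg and R. Rumely, \emph{The capacity pairing}, J. Reine Angew. Math. 434 (1993).

\bibitem[Cin11a]{Cin11a} Z. Cinkir, \emph{The tau constant of a metrized graph and its behavior under graph operations}, Electron. J. Combin. 18 (2011).

\bibitem[Cin11b]{Cin11b} Z. Cinkir, \emph{Zhang's conjecture and the effective Bogomolov conjecture over function fields}, Invent. Math. 183 (2011).

\bibitem[Cin12]{Cin12} Z. Cinkir, \emph{The tau constant and the edge connectivity of a metrized graph}, Electron. J. Combin. 19 (2012).

\bibitem[Cin16]{Cin16} Z. Cinkir, \emph{Families of metrized graphs with small tau constants}, Ann. Comb. 20 (2016).

\bibitem[dJS23]{dJS23} R. de Jong and F. Shokrieh, \emph{Tropical moments of tropical Jacobians}, Canad. J. Math. 75 (2023).

\bibitem[Duf62]{Duf62} R. J. Duffin, \emph{The extremal length of a network}, J. Math. Anal. Appl. 5 (1962).

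\bibitem[GLN24]{GLN24} R. Gross, G. Lachman and A. Nachmias, \emph{A sharp lower bound on the small eigenvalues of surfaces}, arXiv:2407.21780.

\bibitem[Jae79]{Jae79} F. Jaeger, \emph{Flows and generalized coloring theorems in graphs}, J. Combin. Theory Ser. B 26 (1979).

\bibitem[LSW21]{LSW21} N. Looper, J. Silverman and R. Wilms, \emph{A uniform quantitative Manin--Mumford theorem for curves over function fields}, arXiv:2101.11593.

\bibitem[LOG18]{LOG18} R. Lyons and S. Oveis Gharan, \emph{Sharp bounds on random walk eigenvalues via spectral embedding}, Int. Math. Res. Not. (2018).

\bibitem[Mag20]{Mag20} A. Magazinov, \emph{A proof of a conjecture by Haviv, Lyubashevsky and Regev on the second moment of a lattice Voronoi cell}, Adv. Geom. 20 (2020).

\bibitem[NW61]{NW61} C. St. J. A. Nash-Williams, \emph{Edge-disjoint spanning trees of finite graphs}, J. London Math. Soc. 36 (1961).

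\bibitem[Tut61]{Tut61} W. T. Tutte, \emph{On the problem of decomposing a graph into $n$ connected factors}, J. London Math. Soc. 36 (1961).

\bibitem[Wil26]{Wil26} R. Wilms, \emph{A uniform lower bound for the Zhang--Kawazumi invariant and applications to the Bogomolov conjecture}, arXiv:2609.35736.

\bibitem[YYZ26]{YYZ26} J. Yu, X. Yuan and S. Zhou, \emph{Quantitativity on the number of rational points in the Mordell conjecture}, arXiv:2602.01820.

\end{thebibliography}

\end{document}
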